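\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EQ}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\fs}{\mathrm{fs}}
\newcommand{\law}{\stackrel{\mathrm{law}}{=}}
\newcommand{\br}[1]{\langle #1\rangle}
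\newcommand{\vv}{\,|\,}

\title{Scaling limit and variance asymptotics of the half-space KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the half-space KPZ equation with Neumann parameter $u$ converges under $1{:}2{:}3$ scaling to the half-space KPZ fixed point, and that its Green's function converges to the half-space directed landscape. This holds in the whole critical window $ut^{1/3}\to c\in\R$ and for every fixed $u>0$. For stationary Brownian data we determine the asymptotic variance of the height at the wall, uniformly in $u\in\R$. In particular, the variance is of order $t^{2/3}+|u|t$, which includes the lower bound left open by Gu and Tao. Outside the critical window we prove Gaussian fluctuations and find the exact localization length of the polymer. The proof exchanges the equation for the landscape in one thin time slab after another, using stationarity, time reversal and the known full-space limit.
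\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}
Consider the Kardar--Parisi--Zhang (KPZ) equation on the half-line, with boundary parameter $u\in\R$ and space-time white noise $\xi$:
\begin{equation}\label{eq:kpz}
\partial_tH_u=\tfrac12\partial_x^2H_u+\tfrac12(\partial_xH_u)^2+\xi,\qquad \partial_xH_u|_{x=0}=u,\qquad t,x\ge0.
\end{equation}
Unless stated otherwise, the initial condition is $W_u(x)=W(x)+ux$, where $W$ is a standard Brownian motion independent of $\xi$. The solution is the Hopf--Cole one,
\begin{equation}\label{eq:HC}
H_u(t,x)=\log\int_0^\infty\cZ_{u-\frac12}(t,x\vv0,y)\,e^{W_u(y)}\,\dd y,
\end{equation}
where $\cZ_\mu$ is the Green's function of the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ with $\partial_xZ=\mu Z$ at $x=0$. This solution is stationary \cite{BC}: at each time, $H_u(t,\cdot)-H_u(t,0)$ has the law of $W_u$. The normalized integrand in \eqref{eq:HC} is the quenched density of the endpoint $X_t$ of the polymer started at $(t,x)$. We write $\Q^{u,t}_x$ and $\EQ^{u,t}_x$ for the quenched law and expectation.

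Gu and Tao \cite{GT} proved that
\begin{equation}\label{eq:GT}
\Var[H_u(t,0)]=2\,\E\EQ^{u,t}_0[X_t]-ut,\qquad |u|t\le\Var[H_u(t,0)]\le|u|t+2\psi'(2|u|),
\end{equation}
where $\psi'(z)=\sum_{n\ge0}(n+z)^{-2}$. They also proved that the variance is $O(t^{2/3})$ for $|u|\le t^{-1/3}$. Three questions remained: a matching lower bound when $|u|\ll t^{-1/3}$, the limit law of the height, and the sharpness of the upper bound in \eqref{eq:GT}. We answer all three, and we then find the scaling limit for general initial data.

For $T\ge1$ and $c\in\R$, put $u=cT^{-1/3}$ and
\begin{equation}\label{eq:scale}
\begin{aligned}
h^T_c(t,x)&=T^{-1/3}\Big(H_u(Tt,T^{2/3}x)+\frac{Tt}{24}\Big),\\
\cL^T_c(y,s;x,t)&=T^{-1/3}\Big(\log\big[T^{2/3}\cZ_{u-\frac12}(Tt,T^{2/3}x\vv Ts,T^{2/3}y)\big]+\frac{T(t-s)}{24}\Big).
\end{aligned}
\end{equation}
Then $h^T_c(0,x)=B_c(x):=B(x)+cx$ for a standard Brownian motion $B$. Let $\mathscr L^\rho$, $\rho\in\R\cup\{-\infty\}$, be the half-space directed landscape of Dauvergne and Zhang \cite{DZ}. For $c\in\R\cup\{+\infty\}$ we normalize it as
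\begin{equation}\label{eq:norm}
\cL^\infty_c(y,s;x,t)=2^{-1/3}\mathscr L^{\rho}(2^{-1/3}y,s;2^{-1/3}x,t),\qquad\rho=-2^{-1/3}c.
\end{equation}
For $c\in\R$ and $B$ independent of $\cL^\infty_c$, the stationary half-space KPZ fixed point is
\[
h^\infty_c(t,x)=\sup_{y\ge0}\{B_c(y)+\cL^\infty_c(y,0;x,t)\},\qquad h^\infty_c(0,\cdot)=B_c.
\]
Let $\cC$ be the space of continuous functions on $[0,\infty)$, with locally uniform convergence.

\begin{theorem}\label{thm:stat}
If $c_T\to c\in\R$ as $T\to\infty$, then
\[
\big(h^T_{c_T}(0,\cdot),h^T_{c_T}(1,\cdot)\big)\Rightarrow\big(h^\infty_c(0,\cdot),h^\infty_c(1,\cdot)\big)\quad\text{in }\cC\times\cC.
\]
For each $x\ge0$, all moments of $h^T_{c_T}(1,x)$ converge as well.
\end{theorem}

This gives the variance for all boundary parameters at once.

\begin{theorem}\label{thm:var}
The function $V(c)=\Var[h^\infty_c(1,0)]$ is continuous and even, it satisfies $|c|<V(c)\le|c|+\frac1{2c^2}$, and
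\begin{equation}\label{eq:unif}
\lim_{t\to\infty}\ \sup_{u\in\R}\Big|t^{-2/3}\Var[H_u(t,0)]-V(ut^{1/3})\Big|=0.
\end{equation}
Moreover, there is a universal constant $C$ such that, for all $u\in\R$ and $t\ge1$,
\begin{equation}\label{eq:twosided}
C^{-1}(t^{2/3}+|u|t)\le\Var[H_u(t,0)]\le C(t^{2/3}+|u|t).
\end{equation}
\end{theorem}

In the extended critical regime of \cite{GT}, where $ut^{1/3}\to0$, we thus have $\Var[H_u(t,0)]\sim V(0)t^{2/3}$ and $\E\EQ^{u,t}_0[X_t]\sim\frac12V(0)t^{2/3}$, with $V(0)>0$. The next result concerns parameters outside the critical window.

\begin{theorem}\label{thm:off}
Let $t\to\infty$, and let $u=u(t)$ satisfy $|u|t^{1/3}\to\infty$. Then
\begin{equation}\label{eq:clt}
\frac{H_u(t,0)-(\frac{u^2}2-\frac1{24})t}{\sqrt{|u|t}}\Rightarrow N(0,1).
\end{equation}
If $u$ is also negative and bounded, then
\begin{equation}\label{eq:loclength}
\E\EQ^{u,t}_0[X_t]\sim\psi'(2|u|).
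\end{equation}
In particular, $\Var[H_u(t,0)]=|u|t+2\psi'(2|u|)+o(1)$ for every fixed $u\neq0$.
\end{theorem}

Our last theorem removes the stationarity assumption. The case $c=+\infty$ includes every fixed $u>0$.

\begin{theorem}\label{thm:land}
Let $c_T\to c\in\R\cup\{+\infty\}$, with $u_T=c_TT^{-1/3}$ bounded.
\begin{enumerate}
\item[(i)] For any finite family of times $s_i<t_i$, the functions $\cL^T_{c_T}(\cdot,s_i;\cdot,t_i)$ converge jointly in law to $\cL^\infty_c(\cdot,s_i;\cdot,t_i)$, locally uniformly on $[0,\infty)^2$.
\item[(ii)] Let $g^T\to g$ in $\cC$, with $g^T(y)\le K(1+y)$ for a fixed $K$. Let $H$ solve \eqref{eq:kpz} with parameter $u_T$ and initial condition $T^{1/3}g^T(T^{-2/3}\,\cdot)$. Then
\[
T^{-1/3}\Big(H(Tt,T^{2/3}x)+\frac{Tt}{24}\Big)\Rightarrow\sup_{y\ge0}\{g(y)+\cL^\infty_c(y,0;x,t)\},
\]
locally uniformly in $x$, and jointly for finitely many times $t>0$ and initial conditions.
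\end{enumerate}
\end{theorem}

One ingredient is the following time reversal. It extends the symmetry $H_u(t,0)\law H_{-u}(t,0)$ of \cite[Proposition 1.5]{GT} to entire profiles.

\begin{proposition}\label{pr:rev}
For $T\in[1,\infty]$, $c\in\R$ and $t>0$,
\[
\big(h^T_c(t,0)-h^T_c(t,\cdot),\ h^T_c(t,0)-h^T_c(0,\cdot)\big)\law\big(h^T_{-c}(0,\cdot),\ h^T_{-c}(t,\cdot)\big).
\]
\end{proposition}

\subsection{Context}
The depinning transition at $u=0$ was predicted by Kardar \cite{Kar}. For the equation started from a droplet at the wall, one-point limits at the wall were proved in \cite{BBCW,Par,IMS}, and Das and Serio \cite{DS} proved tightness of the rescaled spatial profile. For stationary data, Barraquand, Krajenbrink and Le Doussal \cite{BKL,BKL2} predicted Gaussian fluctuations for fixed $u\ne0$ and a family of limit laws in the critical window. Stationary one-point limits have been derived from exact formulas for half-space last passage percolation (LPP) \cite{BFO} and for the half-space log-gamma polymer \cite{ZZ}. For the stationary equation itself, the closest earlier work is \cite{GT}. The case of fixed $u$ in \eqref{eq:loclength} is conjectured in Remark~1.9 there.

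On the full line, the KPZ equation converges to the KPZ fixed point \cite{QS,Vir} and to the directed landscape \cite{Wu}. Half-space models observed far from the wall have the full-space limits \cite{DS,XZ}. At the wall, the fixed point was obtained from TASEP in \cite{Zha}. The landscape was constructed from exponential LPP and colored TASEP in \cite{DZ}, and Chen \cite{Chen} proved that polynuclear growth converges to it. All of these are zero-temperature models. For the KPZ equation, convergence to the fixed point is named in \cite[Remark 1.5]{DZ} as the main missing ingredient. Syed \cite[Section 1.2]{Syed} has announced future work on the case $u=0$ by a different method.

\subsubsection{The replacement argument}
We cut the time interval into slabs of width $\eps$ and exchange the equation for the landscape one slab at a time. Both dynamics preserve $B_c$, so every hybrid is stationary. Within a slab, the wall is felt up to a distance $\delta\approx\eps^{2/3}$. One expects the polymer to be this close to the wall with probability $\delta^{1/2}$, and its free energy then to change by $\delta^{1/2}$. A direct estimate would therefore give an error of about $\eps^{2/3}$ per slab, whereas we need $o(\eps)$.

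The gain comes from time reversal. It lets us write the observable in terms of one functional of the bottom profile of the slab and one functional of the top profile. By locality, the whole bottom profile and the top profile beyond $\delta$ have almost the same joint law as in full space. By time reversal, this also holds with top and bottom exchanged. Only a mixed second difference can then distinguish the two boundary dynamics. An estimate for Brownian motion in a wedge bounds it by about $\delta^{5/3}\approx\eps^{10/9}$.

Lindeberg replacement in time was used by Dauvergne and Zhang \cite{DZ24,DZ} to pass from the fixed point to the landscape. There the two models have the same transition probabilities by assumption, while here that is the conclusion. Probing a model with perturbations of stationary data is in the spirit of \cite{QS,Vir}. Lemma~\ref{le:path} is a stationary variant of the path estimates in \cite{DZhu}, and the comparison of increments in Lemma~\ref{le:tight} follows the idea of \cite{CP}. The reversal of the exclusion process behind Proposition~\ref{pr:rev} is classical.

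\subsubsection{Scope}
The convergence in Theorem~\ref{thm:land} is locally uniform in space and finite-dimensional in time. We do not prove tightness in the time variables. The limit laws are identified through the landscape, and we do not check them against the Fredholm determinant formulas predicted in \cite{BKL,BKL2}.

\subsubsection{Organization of the paper}
Section~\ref{se:prelim} lists the results that we quote. Section~\ref{se:loc} compares the half-space and full-space dynamics, and Section~\ref{se:rev} proves Proposition~\ref{pr:rev}. The replacement argument and the proof of Theorem~\ref{thm:stat} are in Section~\ref{se:repl}. Theorems~\ref{thm:var} and~\ref{thm:off} are proved in Section~\ref{se:var}, and Theorem~\ref{thm:land} in Section~\ref{se:land}.

\subsection{Notations}
\begin{enumerate}
\item[(i)] $\Prob$ and $\E$ average over the environment and the initial data, and $\Rightarrow$ is convergence in law. Constants $C$ may change from line to line.
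\item[(ii)] For an interval $I$, let
\[
\br g^T_I=T^{-1/3}\log\int_Ie^{T^{1/3}g(y)}\dd y,\qquad\br g^\infty_I=\sup_Ig.
\]
We omit $I$ when $I=[0,\infty)$. These maps are monotone and commute with adding constants, so they are $1$-Lipschitz in the supremum norm on $I$. If $I$ is compact with nonempty interior and $g^T$ converges uniformly to a continuous $g$, then $\br{g^T}^T_I\to\br g^\infty_I$ (Laplace's principle).
\item[(iii)] For $T\in[1,\infty]$, let $\sS^{T,c}_tg(x)=\br{g+\cL^T_c(\cdot,0;x,t)}^T$ and $\sS^{T,c}_0g=g$. Thus $h^T_c(t,\cdot)=\sS^{T,c}_tB_c$.
\item[(iv)] The function $g|_M$ equals $g$ on $[0,M]$ and $-\infty$ elsewhere.
\end{enumerate}

\section{Preliminaries}\label{se:prelim}

\subsection{The half-space equation}
The Green's function $\cZ_\mu$ is positive, jointly continuous in all variables including $\mu$, stationary in time, and independent over disjoint time intervals. It satisfies the Chapman--Kolmogorov identity, and at fixed times its law is invariant under exchange of the two space variables \cite[Proposition 2.7]{GT}.

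Suppressing the times, we have the quadrangle inequality \cite[Lemma 5.1]{GT}: for $y\le y'$ and $x\le x'$,
\begin{equation}\label{eq:quad}
\cL^T_c(y;x')-\cL^T_c(y;x)\le\cL^T_c(y';x')-\cL^T_c(y';x).
\end{equation}
Consequently, for any initial condition, the quenched law of the endpoint increases stochastically with the starting point. The dependence on $c$ has two further properties:
\begin{gather}
c\mapsto\cL^T_c(y;x)\text{ is convex and nonincreasing};\label{eq:convex}\\
\text{for }c<c',\quad\cL^T_c(y;x)-\cL^T_{c'}(y;x)\text{ is nonincreasing in $y$ and in $x$}.\label{eq:tp}
\end{gather}
Indeed, $\mu$ enters the Feynman--Kac approximation of $\cZ_\mu$ \cite[Lemma A.1]{GT} only through the factor $e^{-\mu L}$, where $L\ge0$ is the local time at the wall. This gives \eqref{eq:convex}. Monotonicity in $y$ at $x=0$ is \cite[Lemma 7.1]{GT}. The path-switching proof given there needs only that the two bridges share one endpoint. It applies to any location of that endpoint and to either end, which gives \eqref{eq:tp}.

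Besides \eqref{eq:GT}, we use the following results from \cite[Theorems 1.2, 1.4, 1.7, Proposition 1.5 and Section 4.1]{GT}. For all $u\in\R$,
\begin{gather}
\E H_u(t,x)=\big(\tfrac{u^2}2-\tfrac1{24}\big)t+ux,\label{eq:mean}\\
\Var[H_u(t,0)]\le C(t^{2/3}+|u|t)\qquad(t\ge1),\label{eq:varup}\\
\Cov[H_u(t,x),W(y)]=\E\EQ^{u,t}_x[X_t\wedge y].\label{eq:ibp}
\end{gather}
Two more results are needed only in Section~\ref{se:land}.
\begin{enumerate}
\item[(K1)] \cite{DS} As $T\to\infty$, the process $\cL^T_{c_T}(0,0;\cdot,1)$ is tight in $\cC$ if $c_T=c$ is fixed, and also if $c_T=uT^{1/3}$ with $u>0$ fixed.
\item[(K2)] \cite[Proposition 6.4]{GT} If $c+c'>0$ and $T<\infty$, then $\sS^{T,c}_1B_{-c'}(0)\law\sS^{T,c'}_1B_{-c}(0)$.
\end{enumerate}

\subsection{The full-space equation}
Extend $W$ to a two-sided Brownian motion. Let $H^\fs_u$ solve the KPZ equation on $\R$ with the same noise $\xi$ and initial condition $W_u$, and let $\cZ^\fs$ be the Green's function. The process $W_u$ is again stationary \cite{BG}. Let $\Q^\fs$ be the quenched law of the polymer $(X_r)_{0\le r\le t}$ that runs backwards from $(t,x)$ and has terminal weight $e^{W_u}$. Its paths are continuous. By translation and shear invariance, the annealed law of $(X_r-x-ur)_{r\le t}$ does not depend on $x$ or $u$, and the law of $H^\fs_u(t,0)-W(ut)-u^2t/2$ does not depend on $u$; see \cite{AKQ,AJRS}.

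For all $u\in\R$ and $t,a\ge0$,
\begin{equation}\label{eq:tail}
\Prob\Big(\big|H^\fs_u(t,0)-W(ut)-\big(\tfrac{u^2}2-\tfrac1{24}\big)t\big|>a(1\vee t)^{1/3}\Big)\le Ce^{-a/C}.
\end{equation}
It suffices to take $u=0$. For large $t$, this is a weak form of the tail bounds for Brownian data in \cite{CG}. For bounded $t$, it follows from the boundedness of $\E e^{\pm H^\fs_0(t,0)}$. By stationarity $\E H^\fs_u(t,0)$ is additive in $t$, so \eqref{eq:tail} shows that $H^\fs_u$ also has mean \eqref{eq:mean}.

Define $f^T_c$ and $\cL^T_\fs$ from $H^\fs_u$ and $\cZ^\fs$ as in \eqref{eq:scale}. Let $\cL^\infty_\fs$ be the directed landscape \cite{DOV}, normalized as in \eqref{eq:norm}, and let
\[
f^\infty_c(t,x)=\sup_{y\in\R}\{B_c(y)+\cL^\infty_\fs(y,0;x,t)\},\qquad f^\infty_c(0,\cdot)=B_c.
\]
Wu \cite{Wu} proved that $\cL^T_\fs(\cdot,0;\cdot,t)\Rightarrow\cL^\infty_\fs(\cdot,0;\cdot,t)$, locally uniformly on $\R^2$.

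\subsection{The half-space landscape}
We use the following facts from \cite{DZ}, for $c\in\R$.
\begin{enumerate}
\item[(L1)] (Theorems 1.1, 1.3, 1.9, 1.10 and Section 1.1.2.) The landscape $\cL^\infty_c$ is the locally uniform limit in law of rescaled half-space exponential LPP, and also of the Poisson-avoiding metric that drives half-line TASEP. Geodesics exist. In a coupling with almost sure convergence, prelimiting geodesics with converging endpoints are precompact, and their limit points are geodesics. The landscape is continuous and satisfies the metric composition law. It inherits from the prelimits independent stationary time increments and symmetry in the space variables. A $1{:}2{:}3$ rescaling turns $\cL^\infty_c$ on $[0,t]$ into $\cL^\infty_{ct^{1/3}}$ on $[0,1]$.
\item[(L2)] (A weak form of Theorem 1.6.) There is a random $\Lambda$ with $\Prob(\Lambda>a)\le Ce^{-a^{3/2}/C}$ such that, for all $x,y$ and $0\le s<t\le1$,
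\[
\Big|\cL^\infty_c(y,s;x,t)+\frac{(x-y)^2}{2(t-s)}\Big|\le\Lambda\,(t-s)^{0.33}\log^2(2+|x|+|y|).
\]
\end{enumerate}
Full-space exponential LPP and its geodesics converge to $\cL^\infty_\fs$ in the same sense \cite{DV}, and $\cL^\infty_\fs$ satisfies (L2) by \cite[Corollary 10.7]{DOV}. The remaining facts from \cite{DZ} are needed only in Section~\ref{se:land}.
\begin{enumerate}
\item[(L3)] (Two-point estimates.) For each $p<\infty$, the map $(y,s;x,t)\mapsto\cL^\infty_c(y,s;x,t)\in L^p(\Prob)$ is H\"older continuous of order $1/4$ on compact subsets of its domain.
\item[(L4)] (Characterization.) Let $\cM$ be a continuous random function on the same domain, with independent time increments and with $\cM(y,s;x,t)\ge\cM(y,s;z,r)+\cM(z,r;x,t)$ for $s<r<t$. Suppose that $\cM$ has fixed point marginals: for all $s<t$ and all upper semicontinuous $g$ with a linear upper bound, $\sup_y\{g(y)+\cM(y,s;\cdot,t)\}$ has the same law as it has for $\cL^\infty_c$. Then $\cM\law\cL^\infty_c$.
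\item[(L5)] (Section 1.1.2.) $\cL^\infty_c\Rightarrow\cL^\infty_{+\infty}$ as $c\to+\infty$.
\end{enumerate}

\section{Locality: comparison with the full-space dynamics}\label{se:loc}

The following estimates hold for the equation and for the landscape, with common constants.

\begin{proposition}\label{pr:loc}
Fix $c\in\R$. There is $C=C(c)$ such that, for all $T\in[1,\infty]$ and $t\in(0,1]$ with $Tt\ge1$, the following hold.
\begin{enumerate}
\item[(a)] There is a coupling in which $h^T_c(0,\cdot)=f^T_c(0,\cdot)$ on $[0,\infty)$ and
\[
\E\Big[1\wedge\sup_{x\ge t^{0.65}}|h^T_c(t,x)-f^T_c(t,x)|\Big]\le Ct^2.
\]
\item[(b)] For all $M\ge1$,
\[
\E\Big[1\wedge\sup_{x\le M/2}\big(\sS^{T,c}_tB_c(x)-\sS^{T,c}_t(B_c|_M)(x)\big)\Big]\le Ce^{-M^{3/2}/C}.
\]
\end{enumerate}
\end{proposition}

By enlarging $C$, we may assume that $t$ is small in (a) and that $M$ is large in (b). Part (b) holds trivially for $t=0$.

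\subsection{The equation}
We first bound the transversal fluctuations of the full-space polymer.

\begin{lemma}\label{le:path}
There is a universal $C$ such that, for $t\ge1$ and $a\ge0$,
\[
\E\,\Q^\fs\Big(\max_{r\le t}|X_r-x-ur|\ge at^{2/3}\Big)\le Ce^{-a^2/C}.
\]
\end{lemma}

\begin{proof}
Take $x=u=0$. Fix $0\le r<r'\le t$ and $\lambda>0$, and put $s=r'-r$. The quenched expectation of $e^{\lambda(X_{r'}-X_r)}$ equals $\exp(\hat H(t,0)-H^\fs_0(t,0))$. Here $\hat H$ evolves like $H^\fs_0$, except that the function $y\mapsto\lambda y$ is added at time $t-r'$ and subtracted at time $t-r$. On the three resulting time intervals, $\hat H$ is a stationary solution with drift $0$, $\lambda$ and $0$, respectively. Apply \eqref{eq:tail} to its three increments at the origin and to $H^\fs_0(t,0)$. This gives
\[
\hat H(t,0)-H^\fs_0(t,0)=\tfrac12\lambda^2s+\sqrt{\lambda s}\,G+t^{1/3}\chi,
\]
where $G$ is a standard Gaussian and $\Prob(|\chi|>b)\le Ce^{-b/C}$. Choose $\lambda=at^{1/6}s^{-1/2}$, so that $\lambda^2s=a^2t^{1/3}$ and $\lambda s=at^{2/3}(s/t)^{1/2}\le at^{2/3}$. By Markov's inequality,
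\[
\Q^\fs\big(X_{r'}-X_r\ge at^{2/3}(s/t)^{1/2}\big)\le\exp\Big(t^{1/3}\big(-\tfrac{a^2}2+\sqrt a\,|G|+|\chi|\big)\Big).
\]
The annealed probability is therefore at most $e^{-a^2/4}+\Prob(\sqrt a\,|G|+|\chi|>a^2/4)\le Ce^{-a^2/C}$. The same holds for $-X$ by symmetry. Thus, under the annealed law, the continuous process $(t^{-2/3}X_{tv})_{v\in[0,1]}$ has sub-Gaussian increments for the metric $|v-v'|^{1/2}$. Dudley's chaining bound finishes the proof.
\end{proof}

\begin{corollary}\label{co:bulk}
For $c\in\R$ and $t>0$, we have $(f^T_c(0,\cdot),f^T_c(t,\cdot))\Rightarrow(f^\infty_c(0,\cdot),f^\infty_c(t,\cdot))$, locally uniformly.
\end{corollary}

\begin{proof}
Restrict the integral defining $f^T_c(t,x)$ to $[-M,M]$. By Lemma~\ref{le:path}, this changes its value by at most $T^{-1/3}\log2$, outside an event whose probability tends to $0$ as $M\to\infty$, uniformly in large $T$. Wu's theorem and Laplace's principle then give the convergence of finite-dimensional distributions. Tightness follows, because both profiles have Brownian increments.
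\end{proof}

\begin{lemma}\label{le:dom}
For $u\in\R$, $t,x>0$ and $M\in(0,\infty]$, almost surely
\[
\int_0^M\cZ_{u-\frac12}(t,x\vv0,y)e^{W_u(y)}\dd y\ \ge\ e^{H^\fs_u(t,x)}\,\Q^\fs\big(0<X_r<M\text{ for all }r\le t\big).
\]
\end{lemma}

\begin{proof}
Fix $y>0$ and suppress the arguments $(t,x\vv0,y)$. Let $\cZ^D$ be the chaos series of the Green's function, built from the heat kernel killed at $0$. As $\mu\to\infty$, the Robin heat kernels decrease to the killed kernel. Dominated convergence in the chaos series gives $\cZ_\mu\to\cZ^D$ in $L^2$. By \eqref{eq:convex}, $\cZ_{u-1/2}\ge\cZ^D$.

Next, write $\cZ^\fs$ as a convolution over the positions at the times $jt2^{-n}$, $0<j<2^n$. Let $\cZ^{(n)}$ be the result of restricting these positions to $(0,\infty)$. The factors depend on the noise in disjoint time intervals. Hence each chaos kernel of $\cZ^{(n)}$ is that of $\cZ^\fs$, multiplied by the probability that Brownian motion pinned at the given space-time points is positive at all times $jt2^{-n}$. These kernels decrease almost everywhere to those of $\cZ^D$. So $\cZ^{(n)}\downarrow\cZ^D$, in $L^2$ and almost surely. By the definition of $\Q^\fs$, the integral $\int_0^M\cZ^{(n)}e^{W_u(y)}\dd y$ dominates the right-hand side of the lemma for each $n$. Now let $n\to\infty$.
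\end{proof}

This comparison is one-sided. It becomes two-sided because the two heights have the same mean.

\begin{lemma}\label{le:L1}
There is a universal $C$ such that, for $u\in\R$, $t\ge1$, $a>0$ and $x\ge at^{2/3}+\max(-u,0)\,t$,
\[
\E|H_u(t,x)-H^\fs_u(t,x)|\le C\big(t^{1/3}+\sqrt{|u|t}+\sqrt x\big)e^{-a^2/C}.
\]
\end{lemma}

\begin{proof}
Let $\Delta=H^\fs_u(t,x)-H_u(t,x)$ and $q=\Q^\fs(\min_rX_r\le0)$. Lemma~\ref{le:path} gives $\E q\le Ce^{-a^2/C}$. Lemma~\ref{le:dom} gives $\Delta\le-\log(1-q)$, which is at most $2q$ when $q\le1/2$. Since $\E\Delta=0$,
\[
\E|\Delta|=2\E\Delta_+\le4\E q+2\|\Delta\|_2\,(2\E q)^{1/2}.
\]
Finally, $\|\Delta\|_2\le C(t^{1/3}+\sqrt{|u|t}+\sqrt x)$ by \eqref{eq:varup}, \eqref{eq:tail} and stationarity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:loc} for $T<\infty$]
Put $d(x)=h^T_c(t,x)-f^T_c(t,x)$. After rescaling, Lemma~\ref{le:L1} gives
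\begin{equation}\label{eq:point}
\E|d(x)|\le C\exp(-x^2t^{-4/3}/C)\qquad\text{for }x>2|c|t.
\end{equation}
The increments of $d$ are differences of the increments of two Brownian motions. Hence its H\"older-$\frac13$ seminorm on a unit interval has bounded expectation. If $\E|d|\le\kappa\le1$ throughout such an interval, a grid of mesh about $\kappa^{3/4}$ gives $\E\sup|d|\le C\kappa^{1/4}$ there. Summing over the intervals $t^{0.65}+[j,j+1]$, $j\ge0$, we get
\[
\E\sup_{x\ge t^{0.65}}|d(x)|\le C\exp(-t^{-1/30}/C).
\]
This proves (a).

In (b), the difference is $-T^{-1/3}$ times the logarithm of the quenched probability that the rescaled endpoint lies in $[0,M]$. It is nondecreasing in $x$, so we may take $x=M/2$. Let $q$ be the quenched probability that the rescaled full-space polymer started at $M/2$ leaves $(0,M)$. By Lemma~\ref{le:dom}, the difference is at most $d(M/2)-\log(1-q)$. The expectation in (b) is thus at most $\E|d(M/2)|+2\E q$. By \eqref{eq:point} and Lemma~\ref{le:path}, this is at most $Ce^{-M^2/C}$.
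\end{proof}

\subsection{The landscape}

\begin{proof}[Proof of Proposition~\ref{pr:loc} for $T=\infty$]
Couple half-space and full-space exponential LPP so that they use the same weights at the sites $(i,j)$ with $i>j$. Pass to a joint subsequential limit, realized almost surely. This couples $\cL^\infty_c$ and $\cL^\infty_\fs$. Suppose that, in one of the two landscapes, all geodesics from $(y,0)$ to $(x,t)$ stay in $(0,\infty)$. Then the prelimiting geodesics in that model eventually use only shared weights, so they are admissible paths of the same weight in the other model. Hence the value at $(y,0;x,t)$ in the other landscape is at least as large.

Take $B$ independent of this pair. Choose $\Lambda\ge1$, with the tail stated in (L2), so that (L2) holds for both landscapes and $|B_c(y)|\le\Lambda(|y|^{0.49}+|y|)$ for all $y$.

In either model, let $y$ be a maximizer for the height at $(t,x)$, where $x\ge t^{0.65}$, and put $w=x\vee|y|$. Suppose that a geodesic from $(y,0)$ to $(x,t)$ meets the wall. Split it there, apply (L2) to the pieces, and compare with the competitor $y=x$. We obtain
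\[
\frac{w^2}{2t}\le C\Lambda\big(t^{0.33}+w^{0.49}+w\big).
\]
Since $w\ge t^{0.65}$, this is impossible when $\Lambda\le t^{-0.01}$ and $t$ is small. On that event, the first paragraph shows that each of the two heights dominates the other on $[t^{0.65},\infty)$. As $\Prob(\Lambda>t^{-0.01})\le Ct^2$, part (a) follows.

For (b), suppose that some $x\le M/2$ has a maximizer $y>M$. Comparison with $y=x$ gives $y^2/8\le C\Lambda y$, so $\Lambda\ge M/C$. This has probability at most $Ce^{-M^{3/2}/C}$.
\end{proof}

\section{Time reversal: proof of Proposition~\ref{pr:rev}}\label{se:rev}

Consider the exclusion process on $\{1,2,\dots\}$ with jump rates $p$ to the right and $q$ to the left, and with a reservoir of density $\theta\in(0,1)$. That is, a particle enters the empty site $1$ at rate $p\theta$, and a particle at site $1$ leaves the system at rate $q(1-\theta)$. Start from the Bernoulli$(\theta)$ product measure. Let $\sh^\theta_t(0)$ be twice the number of exits minus twice the number of entries up to time $t$. Let $\sh^\theta_t(x)-\sh^\theta_t(x-1)$ be $1$ if site $x$ is occupied and $-1$ otherwise.

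\begin{lemma}\label{le:asep}
We have $\big(\sh^\theta_t(0)-\sh^\theta_t,\ \sh^\theta_t(0)-\sh^\theta_0\big)\law\big(\sh^{1-\theta}_0,\ \sh^{1-\theta}_t\big)$.
\end{lemma}

\begin{proof}
First work on $\{1,\dots,\ell\}$, with a second reservoir of density $\theta$ at the right end. Let $r$ denote the jump rates and $\nu$ the Bernoulli measure. The rates $\nu(\eta')r(\eta',\eta)/\nu(\eta)$ are those of the same system with $p$ and $q$ exchanged. With the convention $\eta_0=\eta_{\ell+1}=\theta$, the total rates out of $\eta$ in the two systems differ by $(p-q)\sum_{x=0}^\ell(\eta_x-\eta_{x+1})=0$. Hence $\nu$ is invariant, and time reversal exchanges $p$ and $q$. The holes of the reversed process then form the original system with density $1-\theta$. Their height function at time $s$ is $\sh^\theta_t(0)-\sh^\theta_{t-s}$. Let $\ell\to\infty$ in the graphical construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:rev} for $T<\infty$]
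Take $p=\frac12e^{1/\sqrt n}$, $q=\frac12e^{-1/\sqrt n}$ and
\[
\theta_u=\frac{p-\frac12+\frac1{2n}(u-\frac12)}{p-q}=\frac12+\frac u{2\sqrt n}+O(n^{-3/2}).
\]
These are the rates of \cite{CS,Par} for the Robin parameter $u-\frac12$. By \cite{Par}, for every $u\in\R$ and for near-equilibrium initial data that converge after rescaling, the process
\[
n^{-1/2}\sh_{n^2t}(nx)+(p+q-1)n^2t
\]
converges in law to the Hopf--Cole solution of \eqref{eq:kpz}. This applies to Bernoulli data of density $\frac12+\frac u{2\sqrt n}+O(n^{-3/2})$, which converge to $W_u$.

The left side of Lemma~\ref{le:asep} thus converges to the corresponding expression for $H_u$. On the right side, the reservoir has density $1-\theta_u=\theta_{-u}+O(n^{-3/2})$. Replacing this by $\theta_{-u}$ changes the rates of two Poisson clocks by $O(n^{-3/2})$. Over the time interval $[0,n^2t]$, the relative entropy of this change is $O(n^2\cdot n^{-3})$, which tends to $0$. So the right side converges to $(H_{-u}(0,\cdot),H_{-u}(t,\cdot))$. Rescaling by \eqref{eq:scale} gives the claim.
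\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:rev} for $T=\infty$]
By scaling, let $t=1$. Take $p=1$, $q=0$ and $\theta=\frac12-\frac\rho{2\sqrt n}$, with $\rho$ as in \eqref{eq:norm}. Replacing $\theta$ by $1-\theta$ replaces $c$ by $-c$. By \cite[Section 1.1.1 and Theorem 1.3]{DZ}, the rescaled height function, in our normalization, satisfies
\[
h_n(1,x)=\max_{y\ge0}\{h_n(0,y)+\cL_n(y,0;x,1)\}.
\]
Here $\cL_n$ is the rescaled Poisson-avoiding metric. It is independent of $h_n(0,\cdot)$, and $\cL_n\Rightarrow\cL^\infty_c$. By Donsker's theorem and stationarity, both $h_n(0,\cdot)$ and $h_n(1,\cdot)-h_n(1,0)$ converge in law to $B_c$.

It remains to check that the maximizers are tight. By path crossing, $\cL_n$ satisfies \eqref{eq:quad}. So if $x$ has a maximizer $y\ge M$, then
\[
h_n(1,x+1)-h_n(1,x)\ge\cL_n(M,0;x+1,1)-\cL_n(M,0;x,1).
\]
The left side is tight. By (L2), the right side tends to $+\infty$ in probability as $n\to\infty$ and then $M\to\infty$. Hence the maximizers are tight, and $(h_n(0,\cdot),h_n(1,\cdot))\Rightarrow(h^\infty_c(0,\cdot),h^\infty_c(1,\cdot))$. Lemma~\ref{le:asep} now passes to the limit.
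\end{proof}

In particular, $B_c$ is stationary for $\cL^\infty_c$.

\section{Scaling limit at stationarity: proof of Theorem~\ref{thm:stat}}\label{se:repl}

Fix $c\in\R$. Throughout this section, $\eps\in(0,1)$ and $\delta=\eps^{0.65}$.

\subsection{The influence of the wall}
Call $g$ a \emph{test profile} if $g-g(0)=B'+\gamma$, where $B'$ is a standard Brownian motion independent of the environment, and $\gamma$ is a deterministic Lipschitz function with $\gamma'\le-|c|-1$ near infinity. For $U\in\cC$, put
\[
D^T(U)=1\wedge\big(\br U^T_{[0,1]}-\br U^T_{[\delta,1]}\big).
\]
This functional takes values in $[0,1]$ and ignores additive constants. It is $2$-Lipschitz in the supremum norm on $[0,1]$.

\begin{lemma}\label{le:infl}
Let $g$ be a test profile and $t\in[0,1]$. Let $\eta$ be a Brownian motion with drift $c$, independent of $g$ and of the environment. Put
\[
J^T=\E\Big[\E\big[D^T(\sS^{T,c}_tg+\eta)\,\big|\,\eta\big]^2\Big].
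\]
Then both $J^\infty$ and $\limsup_{T\to\infty}J^T$ are at most $C\eps^{1.05}$, where $C$ depends only on $c$ and $\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small and that $g(0)=0$. If $a,a'$ are independent copies of $\sS^{T,c}_tg$, independent of $\eta$, then
\begin{equation}\label{eq:J}
J^T=\E\big[D^T(a+\eta)D^T(a'+\eta)\big].
\end{equation}

\emph{Step 1: Brownian profiles.} We first bound the right side of \eqref{eq:J} when $T=\infty$ and $a,a',\eta$ are independent standard Brownian motions. Then $U=a+\eta$ and $U'=a'+\eta$ have correlation $1/2$. The first time $\tau$ at which $U$ or $U'$ reaches $1$ is therefore the exit time of a planar Brownian motion from a wedge of angle $2\pi/3$. By Spitzer's theorem \cite{Spi}, the exit time from a wedge of angle $\vartheta$ has a finite $p$-th moment when $2p\vartheta<\pi$. Thus $\E\tau^{2/3}<\infty$.

Let $R$ be the larger of $\max_{[0,\delta]}U-U(\delta)$ and $\max_{[0,\delta]}U'-U'(\delta)$. The product $D^\infty(U)D^\infty(U')$ is at most $R^2$. It vanishes unless both $U-U(\delta)$ and $U'-U'(\delta)$ stay below $R$ on $[\delta,1]$. Given $R$, this event has probability $\Prob(R^2\tau>1-\delta\mid R)\le CR^{4/3}$, with $\tau$ taken independent of $R$. Hence
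\[
\E\big[D^\infty(U)D^\infty(U')\big]\le C\,\E R^{10/3}\le C\delta^{5/3}=C\eps^{13/12}.
\]
If the three Brownian motions have drift $c$, the Cameron--Martin formula on $[0,1]$ and H\"older's inequality give the bound $C\eps^{1.07}$. By Laplace's principle and bounded convergence, this also bounds the limit, as $T\to\infty$, of the same expectation with $D^T$ in place of $D^\infty$.

\emph{Step 2: change of measure.} Let $M=(\log(1/\eps))^{3/4}$. Let $\hat g=B'+\hat\gamma$, where $\hat\gamma$ is continuous, equals $\gamma$ on $[0,M]$, and has slope $c$ afterwards. Since $M$ is large, $\hat g|_M\le g\le\hat g$. The law of $\hat g$ has a density with respect to that of $B_c$, and the $L^p$ norm of this density is at most $e^{C(p)M}$. Put $\hat a=\sS^{T,c}_t\hat g$. By Proposition~\ref{pr:loc}(b) and the Cauchy--Schwarz inequality, for all large $T\le\infty$,
\[
\E\Big[1\wedge\sup_{[0,1]}|a-\hat a|\Big]\le Ce^{CM}e^{-M^{3/2}/C}\le C\eps^2.
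\]
So we may replace $a,a'$ in \eqref{eq:J} by independent copies of $\hat a$, at a cost of $C\eps^2$.

Now change the law of both initial profiles to that of $B_c$. By stationarity, the evolved profiles become Brownian motions with drift $c$, up to additive constants. H\"older's inequality and Step~1 give the bound $Ce^{CM}(\eps^{1.07})^{0.99}$. Since $e^{CM}=\eps^{-o(1)}$, this is at most $C\eps^{1.05}$.
\end{proof}

\subsection{Replacing one slab}
Fix points $0=x_1<\dots<x_\ell$ and a number $K\ge|c|+1$. Fix a $C^2$ function $\phi:\R^{\ell\times\ell}\to\R$ that is bounded, with bounded first and second derivatives. With two new independent Brownian motions $B',B''$, define the test profiles
\[
g_i(y)=B'(y)-B'(x_i)-K|y-x_i|,\qquad g'_j(y)=B''(y)-B''(x_j)-K|y-x_j|.
\]
Let $\eps=1/n$ with $n\ge2$, and let $n\le T<\infty$. For $0\le k\le n$, define the hybrid
\[
h^{(k)}=\sS^{\infty,c}_{1-k\eps}\,\sS^{T,c}_{k\eps}B_c,
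\]
in which the two evolutions are independent. Put
\[
E_k=\E\,\phi\Big(\big(\br{g_i-B_c}^T+\br{g'_j+h^{(k)}}^\infty\big)_{i,j}\Big).
\]

\begin{proposition}\label{pr:step}
There is $C$, independent of $n$ and $k$, such that $\limsup_{T\to\infty}|E_{k+1}-E_k|\le C\eps^{1.05}$ for $0\le k<n$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to the slab.} Let $s=k\eps$. The two hybrids differ only on $[s,s+\eps]$. There they use $\sS^{m,c}_\eps$, with $m=T$ for $E_{k+1}$ and $m=\infty$ for $E_k$. Let $\eta_0$ and $\eta_1$ be the profiles at times $s$ and $s+\eps$. The argument of $\phi$ does not change when the same constant is added to the profiles at all times, so we normalize by $\eta_0(0)=0$. Then
\[
(\eta_0,\eta_1)\law\big(h^m_c(0,\cdot),h^m_c(\eps,\cdot)\big).
\]
Given $\eta_0$, the initial profile is independent of the evolution after time $s$. By Proposition~\ref{pr:rev}, we may therefore realize the initial profile as $-\sS^{T,-c}_s(-\eta_0)$, in a new independent environment. The final profile is $\sS^{\infty,c}_{1-s-\eps}\eta_1$. Exchanging the order of integration, and that of the suprema, we can write the entries of the argument of $\phi$ as
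\begin{equation}\label{eq:dual}
\br{g_i+\sS^{T,-c}_s(-\eta_0)}^T+\br{g'_j+\sS^{\infty,c}_{1-s-\eps}\eta_1}^\infty=\br{a_i-\eta_0}^T+\br{b_j+\eta_1}^\infty.
\end{equation}
Here $a_i$ and $b_j$ are the images of $g_i$ and $g'_j$ under the transposed kernels. By symmetry of the kernels,
\[
a_i\law\sS^{T,-c}_sg_i,\qquad b_j\law\sS^{\infty,c}_{1-s-\eps}g'_j.
\]
The three families $(a_i)$, $(b_j)$ and $(\eta_0,\eta_1)$ are independent, and only the last depends on $m$.

\emph{Step 2: cutoff at infinity.} Restrict both brackets on the right of \eqref{eq:dual} to $[0,L]$, where $L\ge1$. On the left, this replaces $-\eta_0$ by $(-\eta_0)|_L$ and $\eta_1$ by $\eta_1|_L$. By Proposition~\ref{pr:loc}(b), the resulting change of the evolved profiles on $[0,L/2]$ tends to $0$ in probability as $L\to\infty$, uniformly in $T$. Before the restriction, each function inside a bracket on the left is, up to a constant, a Brownian motion whose drift is eventually at most $-1$. So $[L/2,\infty)$ contributes negligibly. The cutoff therefore changes $E_k$ and $E_{k+1}$ by amounts that vanish as $T\to\infty$ and then $L\to\infty$.

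For $\alpha,\beta\in\{0,\delta\}$, define
\[
\Phi_{\alpha\beta}(\eta_0,\eta_1)=\E_{a,b}\,\phi\Big(\big(\br{a_i-\eta_0}^T_{[\alpha,L]}+\br{b_j+\eta_1}^\infty_{[\beta,L]}\big)_{i,j}\Big),
\]
where we average only over $(a_i)$ and $(b_j)$. This functional is bounded and is invariant under adding the same constant to both arguments. It is Lipschitz with respect to the supremum norms of $\eta_0$ on $[\alpha,L]$ and of $\eta_1$ on $[\beta,L]$. The bound and the Lipschitz constant depend only on $\phi$. It remains to compare the values of $\E\Phi_{00}(\eta_0,\eta_1)$ for $m=T$ and $m=\infty$, with a bound independent of $L$.

\emph{Step 3: the mixed difference.} For matrices $z,v,w$,
\[
|\phi(z+v+w)-\phi(z+v)-\phi(z+w)+\phi(z)|\le C(1\wedge|v|)(1\wedge|w|).
\]
Also, for either bracket, $0\le\br U_{[0,L]}-\br U_{[\delta,L]}\le\br U_{[0,1]}-\br U_{[\delta,1]}$. Since $(a_i)$ and $(b_j)$ are independent, it follows that
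\[
|\Phi_{00}-\Phi_{0\delta}-\Phi_{\delta0}+\Phi_{\delta\delta}|(\eta_0,\eta_1)\le C\sum_{i,j}\E_a\big[D^T(a_i-\eta_0)\big]\,\E_b\big[D^\infty(b_j+\eta_1)\big].
\]
For both values of $m$, the processes $-\eta_0$ and $\eta_1-\eta_1(0)$ are Brownian motions with drifts $-c$ and $c$. Apply the Cauchy--Schwarz inequality, and then Lemma~\ref{le:infl} with $-c$ and with $c$. For both values of $m$, we get
\begin{equation}\label{eq:mixed}
\limsup_{T\to\infty}\E|\Phi_{00}-\Phi_{0\delta}-\Phi_{\delta0}+\Phi_{\delta\delta}|(\eta_0,\eta_1)\le C\eps^{1.05}.
\end{equation}

\emph{Step 4: the other three terms.} The functionals $\Phi_{0\delta}$ and $\Phi_{\delta\delta}$ depend on $\eta_1$ only through its values on $[\delta,L]$. By Proposition~\ref{pr:loc}(a),
\[
\E\Phi_{\alpha\delta}(\eta_0,\eta_1)=\E\Phi_{\alpha\delta}\big(f^m_c(0,\cdot),f^m_c(\eps,\cdot)\big)+O(\eps^2),\qquad\alpha\in\{0,\delta\}.
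\]
By Proposition~\ref{pr:rev}, the pair $(\eta_0,\eta_1)$ has the law of $(-h^m_{-c}(\eps,\cdot),-h^m_{-c}(0,\cdot))$, up to a common additive constant. The functional $\Phi_{\delta0}$ depends on its first argument only through its values on $[\delta,L]$. So Proposition~\ref{pr:loc}(a), applied with $-c$, gives
\[
\E\Phi_{\delta0}(\eta_0,\eta_1)=\E\Phi_{\delta0}\big(-f^m_{-c}(\eps,\cdot),-f^m_{-c}(0,\cdot)\big)+O(\eps^2).
\]
On the right sides, $m$ enters only through the full-space dynamics. By Corollary~\ref{co:bulk}, the bounded-Lipschitz distance between the laws of these pairs on $[0,L]$, for $m=T$ and for $m=\infty$, tends to $0$ as $T\to\infty$. Hence each of the three expectations changes by $O(\eps^2)+o(1)$ when $m$ changes. Combine this with \eqref{eq:mixed} and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
First let $c_T=c$. The quantities $E_n$ and $E_0$ involve only the equation and only the landscape, respectively, and they do not depend on $n$. Summing Proposition~\ref{pr:step} over $k$ gives $\limsup_T|E_n-E_0|\le Cn^{-0.05}$ for every $n$. Hence $E_n-E_0\to0$.

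In both models, the laws of $\br{g_i-B_c}^T+B_c(x_i)$ and $\br{g'_j+h(1,\cdot)}^\infty-h(1,x_j)$ are determined by the Brownian law of the increments. These variables tend to $0$ in probability as $T\to\infty$ and then $K\to\infty$. Therefore
\[
\big(h^T_c(1,x_j)-h^T_c(0,x_i)\big)_{i,j}\Rightarrow\big(h^\infty_c(1,x_j)-h^\infty_c(0,x_i)\big)_{i,j}.
\]
Since $x_1=0$ and the initial height vanishes there, the finite-dimensional distributions converge. The increments are Brownian, so the convergence holds in $\cC\times\cC$.

For the moments, let $a>1+2|c|$ and write
\[
h^T_c(1,0)=\big[h^T_c(1,0)-h^T_c(1,a)+ca\big]+\big[h^T_c(1,a)-f^T_c(1,a)\big]+\big[f^T_c(1,a)-f^T_c(1,0)-ca\big]+f^T_c(1,0).
\]
The first and third terms are centered Gaussians of variance $a$. The second is controlled by \eqref{eq:point}, and the fourth by \eqref{eq:tail}. Thus $\Prob(|h^T_c(1,0)|>4a)\le Ce^{-a/C}$, uniformly in $T$. All moments of $h^T_c(1,x)$ are therefore bounded in $T$, and so they converge.

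Finally, $c\mapsto h^T_c(1,x)$ is convex, by \eqref{eq:convex} and H\"older's inequality. For $|c_T-c|\le1$, this gives
\[
|h^T_{c_T}(1,x)-h^T_c(1,x)|\le|c_T-c|\,\max_\pm|h^T_{c\pm1}(1,x)-h^T_c(1,x)|.
\]
The right side tends to $0$ in every $L^p$, which proves the general case.
\end{proof}

\section{Variance and endpoint: proofs of Theorems~\ref{thm:var} and~\ref{thm:off}}\label{se:var}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $V_T(c)=\Var[h^T_c(1,0)]$. By Theorem~\ref{thm:stat}, $V_T(c_T)\to V(c)$ whenever $c_T\to c$. Hence $V$ is continuous and $V_T\to V$ locally uniformly. By Proposition~\ref{pr:rev}, $V$ is even. Since $\psi'(z)\le z^{-2}+z^{-1}$, the bounds in \eqref{eq:GT} give
\[
|c|\le V_T(c)\le|c|+\frac1{2c^2}+\frac1{|c|T^{1/3}}.
\]
This proves the upper bound on $V$. It also shows that $|V_T(c)-V(c)|$ is small for large $|c|$, uniformly in $T$, and \eqref{eq:unif} follows.

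By \eqref{eq:GT} and \eqref{eq:ibp}, $V_T(c)+c\ge2\Cov[h^T_c(1,0),B(1)]$. In the limit,
\[
V(c)+c\ge2\Cov[h^\infty_c(1,0),B(1)].
\]
Write $B(y)=(y\wedge1)B(1)+B^\circ(y)$, with $B^\circ$ independent of $B(1)$. Given $B^\circ$ and the landscape, $h^\infty_c(1,0)$ is a nondecreasing and unbounded function of $B(1)$. So the covariance is strictly positive. Thus $V(c)>-c$, and $V(c)>|c|$ because $V$ is even.

The upper bound in \eqref{eq:twosided} is \eqref{eq:varup}. Since $\inf V>0$, the lower bound for $t$ larger than some $t_0$ follows from \eqref{eq:unif} and \eqref{eq:GT}. For $|u|\ge1$ and $t\ge1$, it follows from \eqref{eq:GT} alone. On the remaining compact set $[-1,1]\times[1,t_0]$, the variance is positive by \eqref{eq:ibp}. It is continuous in $(u,t)$, by the continuity of $\cZ$ and the locally uniform moment bounds in \cite[Corollary 2.6 and Proposition 2.8]{GT}. Hence it is bounded away from $0$ there.
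\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:off}]
For \eqref{eq:clt} we may take $u>0$, by Proposition~\ref{pr:rev}. Let $\bar H=H_u(t,0)-\E H_u(t,0)$. Move to $x=at^{2/3}$ by stationarity, apply Lemma~\ref{le:L1} there, move back to $0$ in the full space, and use \eqref{eq:tail}. For $a\ge1$, this gives
\[
\E|\bar H-W(ut)|\le C\sqrt a\,t^{1/3}+C\sqrt{ut}\,e^{-a^2/C}.
\]
Since $t^{1/3}=o(\sqrt{ut})$ and $a$ is arbitrary, $(\bar H-W(ut))/\sqrt{ut}\to0$ in $L^1$. This proves \eqref{eq:clt}.

The same ratio is bounded in $L^2$, so it tends to $0$ in $L^{4/3}$. By \eqref{eq:ibp}, we get $\E\EQ^{u,t}_0[X_t\wedge ut]=\Cov[\bar H,W(ut)]\sim ut$. Hence
\begin{equation}\label{eq:escape}
\E\,\Q^{|u|,t}_0\big(X_t<|u|t/2\big)\to0.
\end{equation}

Now let $u<0$ be bounded. We first show that the starting point of the polymer hardly matters. For $N>0$, Proposition~\ref{pr:rev} gives
\[
\Cov[H_u(t,N)-H_u(t,0),W(N)]=\Cov[H_{|u|}(t,N)-H_{|u|}(t,0),W(N)].
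\]
Apply \eqref{eq:ibp} on both sides, and use $X_t\wedge N\le N$ on the right. We obtain
\begin{equation}\label{eq:forget}
\E\EQ^{u,t}_N[X_t\wedge N]-\E\EQ^{u,t}_0[X_t\wedge N]\le N\,\E\,\Q^{|u|,t}_0(X_t<N).
\end{equation}

Next, we use the polymer with a stationary starting point from \cite[Section 5]{GT}. Let $\tilde W_u$ be an independent copy of $W_u$. Let $\pi_t$ be the probability measure with density proportional to $e^{H_u(t,x)+\tilde W_u(x)}$. By stationarity, $\bar\pi=\E\pi_t$ does not depend on $t$. By \cite[Lemma 5.4]{GT} and its proof, $\bar\pi$ has mean $\psi'(2|u|)$, and
\[
\E\int\pi_t(\dd x)\,\Q^{u,t}_x(X_t\in\cdot)=\bar\pi.
\]
Monotonicity in the starting point gives $\int(y\wedge N)\bar\pi(\dd y)\le\E\EQ^{u,t}_N[X_t\wedge N]+N\bar\pi(N,\infty)$. Together with \eqref{eq:GT} and \eqref{eq:forget}, this yields
\begin{equation}\label{eq:gap}
0\le\psi'(2|u|)-\E\EQ^{u,t}_0[X_t]\le\int_N^\infty\bar\pi(y,\infty)\,\dd y+N\bar\pi(N,\infty)+N\,\E\,\Q^{|u|,t}_0(X_t<N).
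\end{equation}

To bound the tail of $\bar\pi$, let $U=W_u+\tilde W_u$ and $I_y=\int_0^\infty e^{U(y+z)-U(y)}\dd z$. Then $\pi_0(y,\infty)=e^{U(y)}I_y/I_0$. By Dufresne's identity \cite{Duf}, $1/I_y$ is a gamma variable of shape $2|u|$. Put $\lambda=|u|\wedge1$. We bound $\pi_0(y,\infty)$ by its power $\lambda/3$ and apply H\"older's inequality:
\[
\bar\pi(y,\infty)\le\Big(e^{\lambda(\lambda-2|u|)y}\,\frac{\Gamma(2|u|-\lambda)\Gamma(2|u|+\lambda)}{\Gamma(2|u|)^2}\Big)^{1/3}\le Ce^{-u^2y/C}.
\]
The constant is uniform for bounded $u$. Take $N=au^{-2}$ in \eqref{eq:gap}. Eventually $N<|u|t/2$, so by \eqref{eq:escape} the right side is at most $u^{-2}\big(C(1+a)e^{-a/C}+o(1)\big)$. Since $\psi'(2|u|)\ge(2u)^{-2}$ and $a$ is arbitrary, \eqref{eq:loclength} follows. The last assertion of the theorem follows from \eqref{eq:GT} and the symmetry in $u$.
\end{proof}

\section{General initial data: proof of Theorem~\ref{thm:land}}\label{se:land}

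We call the restriction of $\cL^T_c$ to a fixed pair of times a \emph{sheet}. In the next three lemmas, $c\in\R$ is fixed, and we write $\cL^T_c(y;x)=\cL^T_c(y,0;x,1)$ and $\sS^T=\sS^{T,c}_1$. The lemmas hold for any time interval, because a sheet of duration $t$ is a rescaled sheet of duration $1$ with parameters $(Tt,ct^{1/3})$, up to an additive $O(T^{-1/3})$.

\begin{lemma}\label{le:tight}
As $T\to\infty$, the sheets $\cL^T_c$ are tight for locally uniform convergence on $[0,\infty)^2$.
\end{lemma}

\begin{proof}
By (K1) and symmetry, $\cL^T_c(0;\cdot)$ and $\cL^T_c(\cdot;0)$ are tight. Fix $N,R>0$, and put
\[
g(y)=B_c(y)+R\min\big((y-N)_+,1\big),\qquad k(x)=\br{g+\cL^T_c(\cdot;x)}^T_{[N,\infty)}.
\]
By \eqref{eq:quad}, for $y\le N$ and $x\le x'$,
\begin{equation}\label{eq:sandwich}
\cL^T_c(0;x')-\cL^T_c(0;x)\le\cL^T_c(y;x')-\cL^T_c(y;x)\le k(x')-k(x).
\end{equation}
The law of $g$ has a density with respect to that of $B_c$, and this density does not depend on $T$. By stationarity, $\sS^Tg-\sS^Tg(0)$ is therefore tight in $\cC$.

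The function $\sS^Tg-k$ is nonnegative, and it is nonincreasing by \eqref{eq:quad}. At $x=0$, it is at most $T^{-1/3}\log2$ on the event
\[
\br{B_c+\cL^T_c(\cdot;0)}^T_{[0,N]}\le R+\br{B_c+\cL^T_c(\cdot;0)}^T_{[N+1,N+2]}.
\]
For large $R$, this event has probability close to $1$, uniformly in large $T$. So \eqref{eq:sandwich} controls the modulus of continuity in $x$, uniformly in $y\le N$. By symmetry, the same holds with $x$ and $y$ exchanged.
\end{proof}

\begin{lemma}\label{le:marg}
Let $\cM$ be a subsequential limit of these sheets, and let $\sS^\cM g(x)=\sup_y\{g(y)+\cM(y;x)\}$. For every upper semicontinuous $g:[0,\infty)\to[-\infty,\infty)$, the processes $\sS^\cM g$ and $\sS^\infty g$ have the same finite-dimensional distributions.
\end{lemma}

\begin{proof}
Take $B$ independent of $\cM$. By Laplace's principle, $(B_c,\sS^T(B_c|_M))\Rightarrow(B_c,\sS^\cM(B_c|_M))$ along the subsequence. Let $M\to\infty$, and use Proposition~\ref{pr:loc}(b) and Theorem~\ref{thm:stat}. This gives
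\[
(B_c,\sS^\cM B_c)\law(B_c,\sS^\infty B_c).
\]
So the claim holds, with finite values, for almost every $g$ under the law of $B_c$.

Fix $N$, and let $\gamma_R(y)=-R\min((y-N)_+,1)$ for $R\in\mathbb N$. By the Cameron--Martin theorem, for almost every $g$ the claim also holds for all the functions $g+\gamma_R$. Letting $R\to\infty$, we obtain it for $g|_N$. Such $g$ are dense among the continuous functions on $[0,N]$ that vanish at $0$. Both evolutions are $1$-Lipschitz and commute with adding constants, so the claim holds for $g|_N$ whenever $g$ is continuous. Decreasing limits extend it to upper semicontinuous functions on $[0,N]$. Finally, let $N\to\infty$.
\end{proof}

\begin{lemma}\label{le:far}
Fix $K,N>0$, and let $\iota(y)=y$. As $T\to\infty$ and then $M\to\infty$,
\[
\sup_{x\le N}\br{K\iota+\cL^T_c(\cdot;x)}^T_{[M,\infty)}\to-\infty\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
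By \eqref{eq:quad}, the left side is at most
\[
\br{K\iota+\cL^T_c(\cdot;N+1)}^T+\sup_{x\le N}\big[\cL^T_c(M;x)-\cL^T_c(M;N+1)\big].
\]
Lemmas~\ref{le:tight} and~\ref{le:marg}, with $g$ supported at the point $M$, give $\cL^T_c(M;\cdot)\Rightarrow\cL^\infty_c(M;\cdot)$. By (L2), the second term therefore tends to $-\infty$ in probability. For the first term, take $c'>\max(c,K)$. By \eqref{eq:tp}, it is at most
\[
h^T_{c'}(1,N+1)+\sup_{y\ge0}\big(Ky-B_{c'}(y)\big)+\cL^T_c(0;0)-\cL^T_{c'}(0;0).
\]
This is tight and does not depend on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:land}]
\emph{Step 1: part (i) for $c_T=c\in\R$.} Choose a countable dense set of times that contains all $s_i,t_i$. By Lemma~\ref{le:tight}, the sheets with times in this set have joint subsequential limits. Let $\cM$ be one of them. It has independent time increments, and each of its sheets is symmetric in law. The Chapman--Kolmogorov identity and Laplace's principle give
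\[
\cM(y,s;x,t)\ge\sup_{z\ge0}\{\cM(y,s;z,r)+\cM(z,r;x,t)\}.
\]
By Lemma~\ref{le:marg} and independence, both sides have the law of $\cL^\infty_c(y,s;x,t)$. So they are almost surely equal.

It follows that, for a fixed point $(y,s)$, the profiles $\cM(y,s;\cdot,t)$ are obtained from one another by applying independent sheets. By Lemma~\ref{le:marg}, their joint law is the same as for $\cL^\infty_c$. By symmetry of the sheets, the same is true when $(x,t)$ is fixed instead. Thus every increment of $\cM$ in which only one endpoint moves has the same law as for $\cL^\infty_c$. By (L3) and Kolmogorov's criterion, $\cM$ extends continuously to all times.

Continuity preserves independence, the triangle inequality, and the conclusion of Lemma~\ref{le:marg} for compactly supported $g$. The case of general $g$ follows by increasing limits. By (L4), $\cM\law\cL^\infty_c$.

\emph{Step 2: part (i) for $c_T\to c\in\R$.} By \eqref{eq:convex}, for $|c_T-c|\le1$,
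\[
|\cL^T_{c_T}-\cL^T_c|\le|c_T-c|\,\big(\cL^T_{c-1}-\cL^T_c\big).
\]
By Lemma~\ref{le:tight}, on each sheet the right side tends to $0$ locally uniformly, in probability.

\emph{Step 3: part (i) for $c=+\infty$.} Let $\bar c_T=\bar uT^{1/3}$, where $\bar u>0$ is an upper bound for $u_T$. For fixed $K>0$ and large $T$, we have $K\le c_T\le\bar c_T$. By \eqref{eq:convex} and \eqref{eq:tp}, for all $x,y\ge0$,
\begin{equation}\label{eq:corner}
0\le\cL^T_K(y;x)-\cL^T_{c_T}(y;x)\le\cL^T_K(0;0)-\cL^T_{\bar c_T}(0;0).
\end{equation}
By Step~1 and (L5), it suffices to show that the right side tends to $0$ in probability as $T\to\infty$ and then $K\to\infty$. By scaling, we need only treat the unit time interval. By (K2),
\[
\br{B_{-K}+\cL^T_{\bar c_T}(\cdot;0)}^T\law\br{B_{-\bar c_T}+\cL^T_K(\cdot;0)}^T.
\]
In both brackets, large $y$ contribute negligibly, uniformly in $K>0$. This follows from Lemma~\ref{le:far} with $c=0$, together with \eqref{eq:convex}.

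By the equicontinuity in (K1), the right bracket differs from $\cL^T_K(0;0)$ by a term that tends to $0$ in probability as $T\to\infty$. Here we use that $\bar c_T\to\infty$ and $T^{-1/3}\log(T^{1/3}\bar c_T)\to0$. By (K1) again, the left bracket differs from $\cL^T_{\bar c_T}(0;0)$ by a term that tends to $0$ in probability as $T\to\infty$ and then $K\to\infty$. Hence both variables on the right of \eqref{eq:corner} converge in law to $\cL^\infty_{+\infty}(0;0)$ in this iterated limit. Since they are ordered, their difference tends to $0$ in probability.

\emph{Step 4: part (ii).} The rescaled solution is $\sS^{T,c_T}_tg^T$. By (i) and Laplace's principle, $\sS^{T,c_T}_t(g^T|_M)\Rightarrow\sS^{\infty,c}_t(g|_M)$ in $\cC$, jointly for finitely many times, initial conditions and values of $M$. Since $c_T$ is bounded below for large $T$, Lemma~\ref{le:far} and \eqref{eq:convex} show that the contribution of $[M,\infty)$ is negligible as $M\to\infty$, locally uniformly in $x$.
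\end{proof}

\begin{thebibliography}{BBCW18}

\bibitem[AJRS22]{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.

\bibitem[AKQ14]{AKQ} T. Alberts, K. Khanin and J. Quastel, The continuum directed random polymer, \emph{J. Stat. Phys.} 154 (2014).

\bibitem[BBCW18]{BBCW} G. Barraquand, A. Borodin, I. Corwin and M. Wheeler, Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process, \emph{Duke Math. J.} 167 (2018).

\bibitem[BC23]{BC} G. Barraquand and I. Corwin, Stationary measures for the log-gamma polymer and KPZ equation in half-space, \emph{Ann. Probab.} 51 (2023).

\bibitem[BFO20]{BFO} D. Betea, P. L. Ferrari and A. Occelli, Stationary half-space last passage percolation, \emph{Comm. Math. Phys.} 377 (2020).

\bibitem[BG97]{BG} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).

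\bibitem[BKL20]{BKL} G. Barraquand, A. Krajenbrink and P. Le Doussal, Half-space stationary Kardar--Parisi--Zhang equation, \emph{J. Stat. Phys.} 181 (2020).

\bibitem[BKL22]{BKL2} G. Barraquand, A. Krajenbrink and P. Le Doussal, Half-space stationary Kardar--Parisi--Zhang equation beyond the Brownian case, \emph{J. Phys. A} 55 (2022).

\bibitem[CG20]{CG} I. Corwin and P. Ghosal, KPZ equation tails for general initial data, \emph{Electron. J. Probab.} 25 (2020).

\bibitem[Che26]{Chen} K. Chen, Half-space polynuclear growth: KPZ universality, arXiv:2611.01475.

\bibitem[CP15]{CP} E. Cator and L. P. R. Pimentel, On the local fluctuations of last-passage percolation models, \emph{Stochastic Process. Appl.} 125 (2015).

\bibitem[CS18]{CS} I. Corwin and H. Shen, Open ASEP in the weakly asymmetric regime, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[DasZ24]{DZhu} S. Das and W. Zhu, Short- and long-time path tightness of the continuum directed random polymer, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).

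\bibitem[DOV22]{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).

\bibitem[DS25]{DS} S. Das and C. Serio, The half-space KPZ line ensemble and its scaling limit, arXiv:2506.07939.

\bibitem[Duf90]{Duf} D. Dufresne, The distribution of a perpetuity, with applications to risk theory and pension funding, \emph{Scand. Actuar. J.} (1990).

\bibitem[DV21]{DV} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.

\bibitem[DZ24]{DZ24} D. Dauvergne and L. Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.

\bibitem[DZ26]{DZ} D. Dauvergne and L. Zhang, The directed landscape in half-space, arXiv:2604.10020.

\bibitem[GT24]{GT} Y. Gu and R. Tao, Fluctuation exponents of the half-space KPZ at stationarity, arXiv:2410.01653.

\bibitem[IMS22]{IMS} T. Imamura, M. Mucciconi and T. Sasamoto, Solvable models in the KPZ class: approach through periodic and free boundary Schur measures, arXiv:2204.08420.

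\bibitem[Kar85]{Kar} M. Kardar, Depinning by quenched randomness, \emph{Phys. Rev. Lett.} 55 (1985).

\bibitem[Par19]{Par} S. Parekh, The KPZ limit of ASEP with boundary, \emph{Comm. Math. Phys.} 365 (2019).

\bibitem[QS23]{QS} J. Quastel and S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem[Spi58]{Spi} F. Spitzer, Some theorems concerning 2-dimensional Brownian motion, \emph{Trans. Amer. Math. Soc.} 87 (1958).

\bibitem[Sye26]{Syed} F. Syed, From the persymmetric to the half-space Airy sheet, arXiv:2612.06261.

\bibitem[Vir20]{Vir} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.

\bibitem[Wu23]{Wu} X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.

\bibitem[Zha24]{Zha} Xincheng Zhang, TASEP in half-space, arXiv:2409.09974.

\bibitem[Zha26]{XZ} Xinyi Zhang, Bulk directed landscape convergence and phase transitions in half-space models, arXiv:2602.23549.

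\bibitem[ZZ26]{ZZ} J. Zeng and Xinyi Zhang, Stationary log-gamma polymer in half-space, arXiv:2602.19500.

\end{thebibliography}

\end{document}
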